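\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Kazhdan groups and invariant measures on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
By passing to a continuous limit of the Burau representation, we prove
that a Kazhdan group of homeomorphisms of the disc, fixing the boundary,
fixes every point in the support of every invariant probability measure.
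No differentiability is assumed, and the measure is arbitrary. We deduce
that when a lattice in a simple Lie group of higher rank acts
continuously on a compact surface other than the sphere or the projective
plane, every ergodic invariant probability measure lives on a finite
orbit. We also treat mapping classes of the plane minus a Cantor set.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A Kazhdan group cannot act isometrically on Hilbert space without fixing
a point, and Zimmer's program predicts that it should have no interesting
measure preserving actions on surfaces. A homeomorphism of a surface has
no derivative to which the fixed point property could be applied, but it
does braid the points of the surface around one another. We turn this
braiding into linear algebra. In detail, this article
\begin{enumerate}
\item shows that, for a Kazhdan group preserving a Hermitian form with
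  finitely many positive directions, the existence of a maximal positive
  subspace of fixed vectors survives deformation of the form
\item attaches to each nonatomic probability measure on the disc a family
  of such forms, invariant under the homeomorphisms which preserve the
  measure and fix the boundary
\item proves that a Kazhdan group of homeomorphisms of the disc, fixing
  the boundary, fixes the support of every invariant probability measure
  pointwise, even if the group acts only up to isotopy away from that
  support (theorem~\ref{thm:main})
\item proves the same, up to finite index, for Kazhdan groups of
  homeomorphisms isotopic to the identity on any compact surface except
  the sphere and the projective plane (theorem~\ref{thm:surfaces})
\item classifies the invariant probability measures of all continuous
  actions of higher rank simple lattices on those surfaces
  (corollary~\ref{cor:lattices})
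\item proves that a Kazhdan group of mapping classes of the plane minus a
  Cantor set, preserving a probability measure of full support on the
  Cantor set, acts on it through a finite group
  (corollary~\ref{cor:Cantor}).
\end{enumerate}
We do not settle the problem on the sphere or the projective plane; see
section~\ref{sec:sphere}.

\section{Definition of Kazhdan groups and mapping classes}
\begin{definition}
A countable group is \emph{Kazhdan} if each of its unitary
representations with almost invariant vectors has a nonzero invariant
vector.
\end{definition}
The following facts are in Bekka, de la Harpe \& Valette \cite{BHV}.
A Kazhdan group is finitely generated and has finite abelianization. Its
quotients and its subgroups of finite index are Kazhdan. Each of its
affine isometric actions on a Hilbert space has a fixed point. A central
extension of a Kazhdan group is Kazhdan if it has finite abelianization
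(Serre).

\begin{lemma}\label{lemma:central}
Let $\tilde\Gamma$ be a central extension of a Kazhdan group $\Gamma$ by
a finitely generated abelian group $Z$. Then
$\Gamma_1=[\tilde\Gamma,\tilde\Gamma]$ is Kazhdan, and maps onto the
finite index subgroup $[\Gamma,\Gamma]$.
\end{lemma}
\begin{proof}
The group $\Gamma_1$ is a central extension of the Kazhdan group
$[\Gamma,\Gamma]$ by $Z\cap\Gamma_1$, so it is finitely generated. By
Serre's theorem it suffices to show that every homomorphism
$\phi:\Gamma_1\to\mathbb{Q}$ vanishes. As $\mathbb{Q}$ is divisible,
$\phi$ extends to $\Gamma_1Z$, which has some finite index $m$ in
$\tilde\Gamma$. The transfer of $\phi$ is a homomorphism
$\tilde\Gamma\to\mathbb{Q}$ equal to $m\phi$ on $Z$, and it kills
commutators. So $\phi$ kills $Z\cap\Gamma_1$, factors through
$[\Gamma,\Gamma]$, and vanishes.
\end{proof}

\begin{definition}
Let $\Pi$ be a closed square and $K$ a compact subset of its interior.
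Write $\Mod(\Pi,K)$ for the group of homeomorphisms of $\Pi$ which fix
$\partial\Pi$ pointwise and map $K$ onto $K$, modulo those isotopic to
the identity by an isotopy fixing $K\cup\partial\Pi$ pointwise.
\end{definition}
This group acts on $K$. If $K$ is finite, it is a braid group. If $K$ is
a round disc, it is a central extension by $\Z$ of the group of all
orientation preserving homeomorphisms of $K$, the kernel being generated
by the Dehn twist along $\partial\Pi$. For standard facts on braids and
mapping classes see Farb \& Margalit \cite{FarbMargalit}.

\section{State of the art on rigidity of actions on surfaces}
Fisher \cite{Fisher} surveys Zimmer's program. Zimmer \cite{Zimmer}
applied the Kazhdan property to the derivative cocycle; on a surface with
an invariant area form, this produces a measurable invariant Riemannian
metric. For lattices much more is known.
\begin{theorem}[Polterovich \cite{Polterovich}]
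A nonuniform lattice in a connected simple Lie group with finite center
and real rank at least two, acting by smooth area preserving
diffeomorphisms on a closed oriented surface of genus at least two, acts
through a finite group.
\end{theorem}
The proof uses distorted elements, which are supplied by unipotents. The
closest predecessor of our results is the following theorem, which allows
an arbitrary measure.
\begin{theorem}[Franks \& Handel \cite{FranksHandel}]
Let $f$ be a distorted element of the identity component of the group of
$C^1$ diffeomorphisms of a closed oriented surface of genus at least two.
Then $f$ fixes every point in the support of every $f$-invariant
probability measure.
\end{theorem}
They also have versions for the torus and the sphere. Uniform lattices
contain no distorted elements, and need other methods.
\begin{theorem}[Brown, Fisher \& Hurtado \cite{BFH}]
A uniform lattice in $\SL(n,\R)$, $n\ge3$, acting by volume preserving
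$C^2$ diffeomorphisms on a closed manifold of dimension less than $n$,
acts through a finite group.
\end{theorem}
See Brown, Damjanovi\'c \& Zhang \cite{BDZ} for $C^1$ actions. All of
these theorems assume differentiability. We will reach the conclusion of
Franks and Handel for homeomorphisms, with the Kazhdan property in place
of distortion.

Our tools have their own history. The Hermitian form of
section~\ref{sec:Burau} is a version of Squier's form on the Burau
representation \cite{Squier}. Its signature was computed by Deligne \&
Mostow \cite{DeligneMostow}; see also Thurston \cite{Thurston}. Gambaudo
\& Ghys \cite{GG1,GG2} studied area preserving diffeomorphisms through
the braids of randomly chosen points, and related the signatures of
braids to the Burau representation. We will prove what we need about this
form from scratch.

\section{Forms of finite index}
Our Hermitian forms are linear in the first variable and may be
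degenerate. Write $Q(x)=Q(x,x)$. The \emph{index} of $Q$ is the supremum
of the dimensions of the subspaces on which $Q$ is positive definite.
A pointwise limit of forms of index at most $p$ has index at most $p$.

\begin{definition}
Let $Q$ be a Hermitian form of finite index $p$ on a complex vector space
$E$. A \emph{frame} is a basis $v_1,\dots,v_p$ of a positive definite
subspace $V$ of dimension $p$.
\end{definition}
Given a frame, $E=V\oplus V^\perp$ and $Q\le0$ on $V^\perp$. Splitting
$x=x_V+x_\perp$, define a seminorm by
\begin{equation}\label{eq:norm}
\norm{x}^2=Q(x_V)-Q(x_\perp)=2Q(x_V)-Q(x).
\end{equation}
\begin{lemma}\label{lemma:norm}
If the Gram matrix of the frame has all eigenvalues at least $\kappa>0$,
then
\[
|Q(x,y)|\le\norm{x}\norm{y},\qquad
\norm{x}^2\le|Q(x)|+\frac2\kappa\sum_j|Q(x,v_j)|^2.
\]
\end{lemma}
\begin{proof}
For the first inequality, apply Cauchy--Schwarz on each summand. For the
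second, $Q(x_V)$ is the value of the inverse Gram matrix on the numbers
$Q(x,v_j)$.
\end{proof}
It follows that two frames give equivalent seminorms. The constants
depend only on $p$, on lower bounds for the two Gram matrices, and on
upper bounds for the pairings among the vectors of the two frames.
Dividing by the vectors of seminorm zero and completing, we obtain a
space $\hat E$ independent of the frame, called a \emph{Pontryagin space}
\cite{Bognar}. On $\hat E$ the form is nondegenerate of index $p$, every
bounded linear functional is $Q(\cdot,y)$ for a unique $y$, and the norm
of that functional is $\norm{y}$. Linear automorphisms of $E$ preserving
$Q$ extend to bounded operators on $\hat E$.

\section{Pinned actions}
\begin{definition}
A linear action preserving $Q$ is \emph{pinned} if the fixed vectors in
$\hat E$ contain a positive definite subspace of dimension $p$.
\end{definition}
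In this section $\Gamma$ is Kazhdan, with a finite symmetric generating
set $S$.

\begin{lemma}\label{lemma:semidefinite}
If $\Gamma$ acts on $\hat E$ preserving $Q$, and fixes pointwise a
subspace $F$ of dimension $p$ on which $Q\ge0$, then the action is
pinned.
\end{lemma}
\begin{proof}
Write $F=F_+\oplus N$, with $F_+$ positive definite and $N$ the radical
of $F$. Replacing $\hat E$ by $F_+^\perp$, we can assume that $F=N$.
Choose a frame with span $V$. Since $V^\perp$ is negative definite, $N$
projects isomorphically to $V$. Hence
$N^\perp=N\oplus(N^\perp\cap V^\perp)$, and $-Q$ makes $N^\perp/N$ a
Hilbert space.

For each conjugate linear functional $\lambda$ on $N$, the set
\[
\left\{x\in\hat E : Q(x,\cdot)|_N=\lambda\right\}/N
\]
is an affine space over $N^\perp/N$ on which $\Gamma$ acts isometrically.
Let $x+N$ be a fixed point. Then $g\mapsto gx-x$ is a homomorphism
$\Gamma\to N$, so it vanishes, and $x$ is fixed. Letting $\lambda$ run
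through a basis, we find a space $N'$ of fixed vectors paired perfectly
with $N$. The form on $N\oplus N'$ has signature $(p,p)$.
\end{proof}

The next lemma is a simple case of the fixed point theorem of Fisher \&
Margulis \cite{FisherMargulis} for almost isometric actions. Write
$\delta(v)=\max_{s\in S}\norm{sv-v}$.
\begin{lemma}\label{lemma:robust}
There are $\epsilon,C>0$ so that, in any linear action of $\Gamma$ on a
Hilbert space with $\norm{s}\le1+\epsilon$ for all $s\in S$, every vector
$v$ is within $C\delta(v)$ of a fixed vector.
\end{lemma}
\begin{proof}
Let $M=\frac12\left(1+|S|^{-1}\sum_{s\in S}s\right)$. There are constants
$c>0$ and $\rho<1$ so that, in every unitary representation,
$\delta(v)\ge c\norm{v}$ and $\norm{Mv}\le\rho\norm{v}$ for all $v$
perpendicular to the fixed vectors. So for some $n$ we have
$\delta(M^nv)\le\delta(v)/4$ in every unitary representation. The same
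holds in every affine isometric action, since such an action has a fixed
point.

For small $\epsilon$, all actions as in the statement satisfy
$\delta(M^nv)\le\delta(v)/2$. Otherwise there are actions with
$\norm{s}\le1+1/k$ and vectors $v_k$ with $\delta(v_k)=1$ and
$\delta(M^nv_k)>1/2$. The affine actions $x\mapsto g(v_k+x)-v_k$ then
have an ultraproduct, which is an affine isometric action with
$\delta(0)=1$ and $\delta(M^n0)\ge1/2$, a contradiction.

Finally, $\norm{M^nv-v}\le C'\delta(v)$, with $C'$ depending only on $n$
and $\epsilon$. So the vectors $M^{nk}v$ converge to a fixed vector
within $2C'\delta(v)$ of $v$.
\end{proof}

\begin{proposition}\label{prop:persist}
Let a group act linearly on $E$, preserving Hermitian forms $Q_t$, for
$t$ in an interval. Suppose that $Q_t(x,y)$ is continuous in $t$ for all
$x,y\in E$, that all $Q_t$ have the same finite index $p$, and that the
actions on the completions $\hat E_t$ all factor through one Kazhdan
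quotient $\Gamma$. If the action is pinned for one $t$, then it is pinned
for all $t$.
\end{proposition}
\begin{proof}
We show that the set of $t$ for which the action is pinned is open and
closed. Lift the generators $S$ to the group acting on $E$.

Suppose that the action is pinned at $t_0$. Given $\eta>0$, approximate
$p$ orthonormal fixed vectors by vectors $v_1,\dots,v_p\in E$, so closely
that
\[
\left|Q_t(sv_j,v_k)-\delta_{jk}\right|<\eta,\qquad s\in S\cup\{1\},
\]
for $t=t_0$, and hence for $t$ near $t_0$. For such $t$, use the $v_j$ as
a frame in $\hat E_t$. Lemma~\ref{lemma:norm} gives
$\norm{sv_j-v_j}=O(\sqrt\eta)$, with constants depending only on $p$.
Therefore
\[
Q_t(sx,v_j)=Q_t(x,s^{-1}v_j)=Q_t(x,v_j)+O(\sqrt\eta)\norm{x}.
\]
Since $Q_t(sx)=Q_t(x)$, equation~\eqref{eq:norm} gives
$\norm{s}\le1+O(\sqrt\eta)$. If $\eta$ is small,
lemma~\ref{lemma:robust} supplies fixed vectors within $O(\sqrt\eta)$ of
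the $v_j$, and these span a positive definite subspace of dimension $p$.

Now suppose that the action is pinned at $t_n\to t_0$. Choose a frame in
$E$ for $Q_{t_0}$, with span $V$. For large $n$ it is also a frame for
$Q_{t_n}$, and the resulting seminorms satisfy
$\norm{x}_{t_n}\to\norm{x}_{t_0}$ for $x\in E$. A fixed positive definite
subspace of dimension $p$ in $\hat E_{t_n}$ projects isomorphically to
$V$. Let $f_n(v)$ be its vector lying over $v\in V$. By~\eqref{eq:norm},
$\norm{f_n(v)}_{t_n}^2\le2Q_{t_n}(v)$. Along a nonprincipal ultrafilter,
\[
x\mapsto\lim_nQ_{t_n}\left(x,f_n(v)\right)
\]
is therefore an invariant functional, of norm at most
$\sqrt{2Q_{t_0}(v)}$ on $\hat E_{t_0}$. Write it as
$Q_{t_0}(\cdot,f(v))$. The map $f$ is linear, and $f(v)$ is fixed.
Testing against $x\in V$ shows that $f(v)$ lies over $v$. Hence
\[
Q_{t_0}(f(v))=2Q_{t_0}(v)-\norm{f(v)}_{t_0}^2\ge0.
\]
Apply lemma~\ref{lemma:semidefinite} to $f(V)$.
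\end{proof}

\section{The Burau form}\label{sec:Burau}
Let $J$ be the open bottom side of the square $\Pi$. Since $J$ is
contractible, we use all of it as a base point, so a \emph{loop} is a
path with both ends on $J$.
\begin{definition}
A \emph{tongue} is a closed topological disc $A\subset\Pi$ which meets
$\partial\Pi$ in an interval of $J$. Its loop $x_A$ is the rest of its
boundary, run counterclockwise. A \emph{row} is a finite family of
disjoint tongues, numbered from right to left along $J$.
\end{definition}
Fix $t>0$ and a set $X$ of $n$ interior points of $\Pi$. In this section
the boundaries of all tongues miss $X$. The \emph{flux} of a set $W$ is
\[
a(W)=t\,|W\cap X|/n.
\]
Let $\chi$ be the character of $\pi_1(\Pi\setminus X)$ which takes the
value $e^{2\pi it/n}$ on each counterclockwise meridian, so that
$\chi(x_A)=e^{2\pi ia(A)}$. Let $H_X$ be the complex vector space with
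generators $[x]$, for $x\in\pi_1(\Pi\setminus X)$, and relations
\[
[xy]=[x]+\chi(x)[y].
\]
There is a linear functional $\partial$ on $H_X$ with
$\partial[x]=\chi(x)-1$. We note that
\begin{equation}\label{eq:conjugate}
[uxu^{-1}]=\chi(u)[x]-(\partial[x])\,[u].
\end{equation}
Call a row \emph{basic} if it has $n$ tongues, each containing one point
of $X$. The loops of a basic row are a free basis of the fundamental
group, and so give a basis of $H_X$.

\begin{lemma}\label{lemma:form}
There is a unique Hermitian form $Q_X$ on $H_X$ so that, for every row,
with loops $x_j$ and $z_j=\chi(x_j)$,
\begin{equation}\label{eq:form}
Q_X([x_j])=i(z_j-\bar z_j),\qquad
Q_X([x_j],[x_k])=i(z_j-1)(\bar z_k-1)\quad(j<k).
\end{equation}
\end{lemma}
\begin{proof}
Define $Q_X$ by~\eqref{eq:form} on one basic row. For any other row, both
sides of~\eqref{eq:form} are continuous in $t$, so we can assume that $t$
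is irrational. Tongues containing no point of $X$ have $[x_j]=0$ and
$z_j=1$, and can be ignored. For the others, let $\theta_j$ be $\pi$
times the flux and put $e_j=[x_j]/(z_j-1)$. Then $\partial e_j=1$,
and~\eqref{eq:form} reads
\begin{equation}\label{eq:cot}
Q_X(e_j)=-\cot\theta_j,\qquad Q_X(e_j,e_k)=i\quad(j<k).
\end{equation}

Suppose that~\eqref{eq:cot} holds for some row, and merge two adjacent
tongues along $J$. The new loop is $x_jx_{j+1}$, with normalized vector
\[
e=\frac{e^{-i\theta_{j+1}}\sin\theta_j\;e_j
+e^{i\theta_j}\sin\theta_{j+1}\;e_{j+1}}{\sin(\theta_j+\theta_{j+1})}.
\]
Substituting into~\eqref{eq:cot} gives
\begin{equation}\label{eq:merge}
Q_X(e,e_j)=Q_X(e,e_{j+1})=-\cot(\theta_j+\theta_{j+1}).
\end{equation}
The two coefficients of $e$ add up to $1$, so~\eqref{eq:cot} holds for
the merged row.

The braid group is generated by half twists. Hence the loops of any two
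basic rows are related by a sequence of moves
\[
(x_j,x_{j+1})\mapsto(x_jx_{j+1}x_j^{-1},x_j)
\]
and their inverses. By~\eqref{eq:conjugate}, such a move acts on the span
of $e_j,e_{j+1}$ by fixing $e$ and multiplying $e_j-e_{j+1}$ by
$-e^{2\pi it/n}$. These two vectors are orthogonal by~\eqref{eq:merge},
so the move is an isometry of their span. It preserves $\partial$, and
hence the pairings with the other $e_k$. So~\eqref{eq:cot} holds for all
basic rows. Up to homotopy of its loops, every row is obtained from a
basic row by merging and omitting tongues.
\end{proof}
By uniqueness, a homeomorphism $g$ of $\Pi$ fixing $\partial\Pi$
pointwise induces an isometry $H_X\to H_{gX}$, which preserves
$\partial$. For an integer $p\ge0$, let
\[
Q^p_X(x,y)=Q_X(x,y)+(p-t)\,\partial x\,\overline{\partial y}.
\]
\begin{lemma}\label{lemma:index}
If $n>t$ and $|t-p|\le1/2$, then $Q^p_X$ has index at most $p$. If
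$t\notin\Z$, and $b=[x_B]/(e^{2\pi it}-1)$ for a tongue $B\supset X$,
then
\begin{equation}\label{eq:boundary}
Q_X(b,y)=-\cot(\pi t)\,\overline{\partial y}\qquad\text{for all }y\in H_X.
\end{equation}
\end{lemma}
\begin{proof}
Both statements pass to limits in $t$, so assume that $t$ is irrational.
Take a basic row, put $\theta=\pi t/n$, and let $f_k$ be the normalized
vector obtained by merging the first $k$ tongues. By~\eqref{eq:cot},
\eqref{eq:merge} and induction, the vectors
\[
f_1-e_2,\quad f_2-e_3,\quad\dots,\quad f_{n-1}-e_n,\quad f_n=b
\]
form an orthogonal basis. All but the last lie in $\ker\partial$, and
$Q_X(b)=-\cot\pi t$. This proves~\eqref{eq:boundary}. Next,
\[
Q_X(f_k-e_{k+1})=-\cot k\theta-\cot\theta
=-\frac{\sin(k+1)\theta}{\sin k\theta\,\sin\theta}
\]
is positive precisely when an integer lies between $kt/n$ and $(k+1)t/n$.
That happens $\lfloor t\rfloor$ times. Finally
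$Q^p_X(b)=-\cot\pi t+(p-t)$ has the sign of $p-t$. So the index is $p$.
\end{proof}

Say that $c\in H_X$ is a \emph{cycle in} a closed disc $D$ in the
interior of $\Pi$ if $\partial c=0$ and $c$ is a linear combination of
classes $[wyw^{-1}]$, where $w$ is a single path from $J$ to $D$ and the
$y$ are closed paths in $D\setminus X$.
\begin{lemma}\label{lemma:disjoint}
Cycles in disjoint discs are orthogonal.
\end{lemma}
\begin{proof}
By~\eqref{eq:conjugate}, changing the path $w$ multiplies the cycle by a
unit complex number. So we can assume that the two discs, with their
paths, lie in disjoint tongues. Choose a basic row which subdivides both
tongues. By~\eqref{eq:form}, the two cycles $c,c'$ satisfy
$Q_X(c,c')=\pm i\,\partial c\,\overline{\partial c'}=0$.
\end{proof}

\section{Thin strips}
Let $\mu$ be a nonatomic probability measure on a compact set $K$ in the
interior of $\Pi$. A tongue is \emph{null} if its boundary has measure
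zero. A \emph{sampling} is a sequence of finite sets $X_n\subset K$ whose
normalized counting measures converge weakly to $\mu$. Necessarily
$|X_n|\to\infty$. By the law of large numbers, there is a sampling which
misses the boundaries of any finitely many given null tongues.

We want to take the limit of the Burau forms along a sampling. The
difficulty is that the boundaries of two tongues can cross infinitely
often, so we will compare them with polygons. Only countably many
straight lines have positive measure. So, given a sampling, we can
perturb any polygonal arc to have measure zero and to miss all of the
$X_n$. \emph{Polygonal} tongues will always be chosen in this way.

Fix a sampling, an integer $p\ge1$, and $t_0\in I_p=[p-\frac12,p+\frac12]$.
In this section, \emph{eventually} means for all large $n$ and all
$t\in I_p$ near $t_0$. We write $Q$ for $Q^p_{X_n}$.

\begin{lemma}\label{lemma:polygonal}
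For polygonal tongues $A,B$, the numbers $Q([x_A],[x_B])$ converge as
$n\to\infty$, uniformly for $t\in I_p$.
\end{lemma}
\begin{proof}
The boundaries of $A$ and $B$ cut $\Pi$ into finitely many faces. Mark a
point in each face, take a basic row for the marked points, and write
$x_A$ and $x_B$ as words in its loops. These expressions remain valid in
the complement of small discs around the marked points. For each $n$,
some homeomorphism fixing the boundaries of all faces moves the points of
$X_n$ in each face into the corresponding small disc.
By~\eqref{eq:form}, $Q_{X_n}([x_A],[x_B])$ is therefore a trigonometric
polynomial, independent of $n$, in the fluxes of the faces. These fluxes
converge, because the faces have boundaries of measure zero. The term
involving $\partial$ converges for the same reason.
\end{proof}

\begin{lemma}\label{lemma:frame}
Let $T$ be a tongue of sufficiently small measure. There is a row of
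$2p-1$ polygonal tongues, disjoint from $T$, whose fluxes eventually lie
in a compact subset of $(0,1)$, and for which
\[
e_1-e_2,\quad\dots,\quad e_{2p-3}-e_{2p-2},\quad e_{2p-1}
\]
is eventually a frame for $Q$, with Gram matrix bounded below by a fixed
positive constant.
\end{lemma}
\begin{proof}
Let $r=p-t_0$. Choose $a\in(0,1)$ with $a<1-r$ and $\cot\pi a<r$: if
$r\le0$ take $a$ near $1$, and if $r>0$ take $a$ near $1-r$. Then choose
$a'\in(\frac12,1)$ so near $\frac12$ that $(2p-2)a'+a<t_0$.

If $\mu(T)$ is small enough, there is a row of polygonal tongues disjoint
from $T$, with measures as close as we like to
$a'/t_0,\dots,a'/t_0,a/t_0$. Indeed, we can cover nearly all of the
measure outside $T$ by disjoint polygonal discs, each of tiny measure,
since $\mu$ has no atoms. Select groups of discs with nearly the required
total measures, and join each group to $J$ by thin bands along a
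polygonal tree.

By~\eqref{eq:cot}, the $p$ listed vectors are orthogonal. Their values
under $Q$ are eventually close to the positive numbers $-2\cot\pi a'$ and
$r-\cot\pi a$. They form a frame by lemma~\ref{lemma:index}.
\end{proof}
By lemmas~\ref{lemma:norm} and~\ref{lemma:polygonal}, the seminorms
defined by any two such frames are eventually equivalent, with constants
independent of $n$ and $t$. For the same reason each polygonal tongue has
bounded seminorm.

\begin{lemma}\label{lemma:strip}
Let $A$ be a null tongue whose boundary misses the sampling. There are
closed sets $W_\delta$, with $\mu(W_\delta)\to0$ as $\delta\to0$,
polygonal tongues $A_\delta$, and a constant $C$, so that eventually
\[
\norm{[x_A]}\le C,\qquad
\norm{[x_{A_\delta}]-[x_A]}^2\le C\,a(W_\delta)
\]
for all small $\delta$ simultaneously.
\end{lemma}
\begin{proof}
By the Schoenflies theorem there is an embedding
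$\sigma:[0,1]\times[-1,1]\to\Pi$, with $\sigma(\cdot,0)=x_A$, which takes
the two ends $\{0,1\}\times[-1,1]$ into $J$ and everything else into the
interior. Let $W_\delta=\sigma([0,1]\times[-\delta,\delta])$. Its measure
tends to zero, because $A$ is null. Choose $r<1$ so that
$\sigma([r,1]\times[-1,1])$ misses $K$. Then
\[
T=\sigma\left([0,r]\times[-\delta_0,\delta_0]\right)
\]
is a tongue. Fix $\delta_0$ so small that lemma~\ref{lemma:frame} applies
to $T$, and use the resulting frame.

For $\delta<\delta_0$, let $x_{A_\delta}$ be a polygonal arc running
through $W_\delta$ from the first end to the second, without touching its
long sides. Let $\tau$ be one long side of $W_\delta$, moved slightly
outward if necessary to miss $X_n$. Consider the loops
\[
\ell=x_A\tau^{-1},\qquad\ell'=x_{A_\delta}\tau^{-1}.
\]
Each bounds a disc in the strip, of flux at most $m=a(W_\delta)$. The
second end of the strip is free of points of $X_n$, so we can retract
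that end of either disc into $T$. Thus each of $\ell,\ell'$ is homotopic
to the loop of a tongue in $T$ of flux at most $m$, or to the inverse of
such a loop.

These tongues are disjoint from the tongues of the frame.
By~\eqref{eq:form}, $Q([\ell])$ is $O(m)$, and so are the pairings of
$[\ell]$ with the frame. Lemma~\ref{lemma:norm} gives
$\norm{[\ell]}^2=O(m)$, and likewise for $\ell'$. Since
$x_{A_\delta}=\ell'\ell^{-1}x_A$,
\[
[x_{A_\delta}]=[\ell']-\zeta[\ell]+\zeta[x_A],\qquad
\zeta=\chi(\ell')/\chi(\ell),
\]
where $|\zeta|=1$ and $\zeta-1=O(m)$. Applying this for one fixed
$\delta$ shows that $\norm{[x_A]}$ is bounded. Applying it for arbitrary
$\delta$ then gives the second estimate.
\end{proof}

\section{The Burau form of a measure}
\begin{proposition}\label{prop:limit}
For null tongues $A,B$ and $t\ge1/2$, the limit
\[
Q_t(A,B)=\lim_{n\to\infty}Q_{X_n}([x_A],[x_B])
\]
exists along every sampling which misses their boundaries. It is
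independent of the sampling and continuous in $t$.
\end{proposition}
\begin{proof}
The terms involving $\partial$ converge, so we can work with $Q^p_{X_n}$
near a point $t_0\in I_p$. Apply lemma~\ref{lemma:strip} to $A$ and to
$B$, with strips $W_\delta$ and $W'_\delta$. Replacing $A,B$ by
$A_\delta,B_\delta$ changes the pairing by at most a constant times
$\sqrt{a(W_\delta)+a(W'_\delta)}$. The strips are closed, so
$\limsup_na(W_\delta)\le t\mu(W_\delta)$, uniformly in $t$, and likewise
for $W'_\delta$. By lemma~\ref{lemma:polygonal}, the sequence is
uniformly Cauchy near $t_0$ in $I_p$. To compare two samplings,
interleave them.
\end{proof}
Let $E$ be the complex vector space with the null tongues as basis.
Extend $Q_t$ to a Hermitian form on $E$, define a linear functional by
$\partial_tA=e^{2\pi it\mu(A)}-1$, and put
\[
Q^p_t(x,y)=Q_t(x,y)+(p-t)\,\partial_tx\,\overline{\partial_ty}.
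\]
\begin{lemma}\label{lemma:limitIndex}
For $p\ge1$ and $t\in I_p$, the form $Q^p_t$ has index $p$. The form
$Q^0_{1/2}$ has index $0$.
\end{lemma}
\begin{proof}
On the span of finitely many tongues these forms are limits of the forms
of lemma~\ref{lemma:index}, which gives the upper bound. The frames of
lemma~\ref{lemma:frame} give the lower bound in the limit.
\end{proof}
\begin{lemma}\label{lemma:invariance}
Let $g$ be a homeomorphism of $\Pi$ which fixes $\partial\Pi$ pointwise
and preserves $K$ and $\mu$. Then $g$ acts on $E$ preserving $Q_t$ and
$\partial_t$. Its action on the completion of $(E,Q^p_t)$ depends only on
its class in $\Mod(\Pi,K)$.
\end{lemma}
\begin{proof}
The homeomorphism permutes the null tongues, preserving their measures.
If $X_n$ is a sampling then so is $gX_n$, and $g:H_{X_n}\to H_{gX_n}$ is
an isometry. So $Q_t$ is invariant. If $g$ is trivial in $\Mod(\Pi,K)$,
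then $x_{gA}$ and $x_A$ are homotopic in the complement of
$X_n\subset K$. So $gA-A$ is orthogonal to all of $E$, and vanishes in
the completion.
\end{proof}

\section{Raising the flux}
Let $\Gamma\subset\Mod(\Pi,K)$ be a Kazhdan group preserving the
nonatomic probability measure $\mu$. Let $G$ be the group of all
homeomorphisms representing elements of $\Gamma$.
\begin{proposition}\label{prop:pinned}
The action of $G$ on $(E,Q^p_t)$ is pinned for every $p\ge1$ and every
$t\in I_p$.
\end{proposition}
\begin{proof}
By the previous section, proposition~\ref{prop:persist} applies on each
interval $I_p$. The action on $(E,Q^0_{1/2})$ is pinned, since the index
is zero. So it suffices to pass from $Q^p_t$ to $Q^{p+1}_t$ at
$t=p+\frac12$, for each $p\ge0$.

Take a tongue $B$ containing $K$ in its interior, and let
$b=-\frac12B\in E$, so that $\partial_tb=1$. Since $\cot\pi t=0$,
equation~\eqref{eq:boundary} shows that $Q_t(b,\cdot)=0$. Hence
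\[
E=\ker\partial_t\oplus\C b
\]
is an orthogonal splitting for both $Q^p_t$ and $Q^{p+1}_t$. The two
forms agree on the invariant subspace $\ker\partial_t$, while
\[
Q^p_t(b)=-\tfrac12,\qquad Q^{p+1}_t(b)=\tfrac12.
\]
For $g\in G$, the vector $gb-b$ lies in $\ker\partial_t$ and in the
radical of $Q_t$. So $b$ is fixed in both completions.

Take a fixed subspace of dimension $p$ which is positive definite for
$Q^p_t$, and project it along $b$ into the completion of
$\ker\partial_t$. Projection can only increase $Q^p_t$, so the image is
fixed, positive definite and of dimension $p$. Together with $b$ it spans
a fixed subspace of dimension $p+1$, positive definite for $Q^{p+1}_t$.
\end{proof}

\section{Displacement}
\begin{theorem}\label{thm:main}
Let $K$ be a compact subset of the interior of $\Pi$, and let
$\Gamma\subset\Mod(\Pi,K)$ be a Kazhdan group. If $\mu$ is a
$\Gamma$-invariant Borel probability measure on $K$, then $\Gamma$ fixes
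every point of $\supp\mu$.
\end{theorem}
\begin{proof}
The atoms of any given mass form a finite invariant set, and so give a
homomorphism from $\Gamma$ to a braid group. Pure braid groups are
iterated extensions of free groups, so their Kazhdan subgroups are
trivial. Hence the image of $\Gamma$ is finite. Braid groups are torsion
free, so the image is trivial, and every atom is fixed. The nonatomic
part of $\mu$ is invariant, so we can now assume that $\mu$ has no atoms.

Suppose that $g\in G$ moves a point of $\supp\mu$. Choose a small closed
round disc $D$ centered at that point, with $gD\cap D=\emptyset$. Inside
$D$ choose two disjoint polygonal discs of nearly equal positive measure.
Take a thin polygonal tongue $A_0$, missing both, whose boundary meets
$D$ in a single arc. Attach first one disc and then the other to $A_0$,
by thin bands inside $D$. We get polygonal tongues
$A_0\subset A_1\subset A_2$ which agree outside $D$, and we can choose
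$t$ so that
\[
a_j=t\mu(A_j\setminus A_{j-1})\in\left(\tfrac12,1\right),\qquad j=1,2.
\]
Then $t\in I_p$ for some $p\ge1$. Put $z_j=e^{2\pi ia_j}$ and
\[
c=\frac{A_1-z_1A_0}{z_1-1}-\frac{A_2-z_2A_1}{z_2-1}\in E.
\]

Form the same combination in $H_{X_n}$, using the fluxes of $X_n$ in
place of the $a_j$. The numerators are then the classes of the loops
$x_{A_j}x_{A_{j-1}}^{-1}$. These loops follow a common path to $D$, and
go around the two attached discs. So the combination is a cycle in $D$.
The two loops are also homotopic to the loops of a row, so the
combination is the difference of the two normalized vectors of that row.
Similarly $gA_0,gA_1,gA_2$ give a cycle in $gD$. The coefficients
converge as $n\to\infty$, so~\eqref{eq:cot} and
lemma~\ref{lemma:disjoint} give
\[
\partial_tc=0,\qquad
Q_t(c)=-\cot\pi a_1-\cot\pi a_2>0,\qquad Q_t(c,gc)=0.
\]
Therefore $Q^p_t(gc-c)=2Q_t(c)>0$. But $gc-c$ is orthogonal to every
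fixed vector. Together with the fixed subspace from
proposition~\ref{prop:pinned}, it spans a positive definite subspace of
dimension $p+1$, contradicting lemma~\ref{lemma:limitIndex}.
\end{proof}
\begin{remark}
The last step detects a homeomorphism by the measure of a disc which it
displaces, as Hofer's energy--capacity inequality \cite{Hofer} does in
symplectic topology.
\end{remark}
\begin{corollary}\label{cor:disc}
A Kazhdan group acting on a closed disc by homeomorphisms which fix the
boundary pointwise fixes the support of every invariant probability
measure pointwise.
\end{corollary}
\begin{proof}
Take the disc to be $K\subset\Pi$, and extend the action by the identity.
\end{proof}

\section{Compact surfaces}
We first lift measures to the universal cover. This is a case of the
principle, due to Zimmer \cite{Zimmer}, that the Kazhdan property
restricts measurable cocycles as well as homomorphisms.
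\begin{lemma}\label{lemma:lift}
Let $\Sigma$ be a closed flat or hyperbolic surface. Let a Kazhdan group
act on the universal cover $\tilde\Sigma$ by homeomorphisms commuting
with the deck transformations. Every ergodic invariant probability
measure $\mu$ on $\Sigma$ is the projection of an invariant probability
measure on $\tilde\Sigma$.
\end{lemma}
\begin{proof}
For $\lambda>0$, the kernel $e^{-\lambda d(x,y)}$ is positive definite on
the Euclidean and hyperbolic planes \cite{BHV,FarautHarzallah}. So there
are a unitary representation of $\pi_1(\Sigma)$ on a Hilbert space
$\mathcal H$ and a continuous equivariant map
$\xi:\tilde\Sigma\to\mathcal H$, whose image has dense span, with
$\langle\xi(x),\xi(y)\rangle=e^{-\lambda d(x,y)}$.

Our group acts unitarily, by composition, on the equivariant maps
$\tilde\Sigma\to\mathcal H$ whose norm lies in $L^2(\Sigma,\mu)$. Each
generator moves points a bounded distance, so it moves the unit vector
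$\xi$ as little as we like when $\lambda$ is small. Hence for small
$\lambda$ there is a nonzero invariant map $f$.

Choose $o\in\tilde\Sigma$ so that the invariant function
$F(y)=|\langle f(y),\xi(o)\rangle|$ does not vanish almost everywhere.
For deck transformations $\gamma\to\infty$,
\[
F(\gamma y)=\left|\langle f(y),\xi(\gamma^{-1}o)\rangle\right|\to0.
\]
By ergodicity, on almost every fiber of $\tilde\Sigma\to\Sigma$ the
function $F$ has a positive maximum, attained at finitely many points.
Distribute $\mu$ equally among those points.
\end{proof}

\begin{theorem}\label{thm:surfaces}
Let $\Sigma$ be a compact connected surface, possibly with boundary,
other than the sphere or the projective plane. Let a Kazhdan group
$\Gamma$ act on $\Sigma$ by homeomorphisms lying in finitely many isotopy
classes. Then a subgroup of finite index in $\Gamma$ fixes every point in
the support of every $\Gamma$-invariant Borel probability measure.
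\end{theorem}
\begin{proof}
Pass to the subgroup of elements isotopic to the identity, and call it
$\Gamma$ again. We show that $[\Gamma,\Gamma]$ has the stated property.

If $\Sigma$ is a disc, take it to be a round disc $K\subset\Pi$. Pull
back the central extension $\Mod(\Pi,K)$ to $\Gamma$, and apply
lemma~\ref{lemma:central} and theorem~\ref{thm:main}.

Otherwise, double $\Sigma$ if it has boundary, and then pass to the
orientation cover if it is not orientable. The action, the isotopies and
the invariant measures all carry over. So we can assume that $\Sigma$ is
closed, oriented, and flat or hyperbolic.

Let $\tilde\Gamma$ be the group of pairs consisting of an element of
$\Gamma$ and a lift of it to $\tilde\Sigma$ commuting with the deck
transformations. This is a central extension of $\Gamma$ by the center of
$\pi_1(\Sigma)$. By lemma~\ref{lemma:central}, its commutator subgroup
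$\Gamma_1$ is Kazhdan and maps onto $[\Gamma,\Gamma]$. Each lift moves
points a bounded distance, so it extends by the identity to the circle at
infinity. Thus $\Gamma_1$ acts on a closed disc, fixing the boundary.

By lemma~\ref{lemma:lift} and corollary~\ref{cor:disc}, every ergodic
invariant probability measure of $[\Gamma,\Gamma]$ on $\Sigma$ is carried
by fixed points. By ergodic decomposition, so is every invariant
probability measure. The set of fixed points is closed, so it contains
the support.
\end{proof}

\begin{corollary}\label{cor:lattices}
Let $\Gamma$ be a lattice, uniform or not, in a connected simple Lie
group with finite center and real rank at least two. Let $\Gamma$ act by
homeomorphisms on a compact connected surface other than the sphere or
the projective plane. Then a subgroup of finite index fixes the support
of every invariant probability measure pointwise. In particular, the
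ergodic invariant probability measures are the uniform measures on finite
orbits, and these orbits have bounded size.
\end{corollary}
\begin{proof}
The lattice is Kazhdan \cite{BHV}. The disc has only two isotopy classes
of homeomorphisms. In the other cases, double and cover as above to make
the surface closed and oriented. Every homomorphism from $\Gamma$ to the
mapping class group of such a surface has finite image, by Farb \& Masur
\cite{FarbMasur}, who build on Kaimanovich \& Masur
\cite{KaimanovichMasur}. So theorem~\ref{thm:surfaces} applies.
\end{proof}

\section{Cantor sets}
Let $C\subset\R^2$ be a Cantor set. Write $\Mod(\R^2,C)$ for the group of
orientation preserving homeomorphisms of the plane preserving $C$, modulo
isotopy relative to $C$.
\begin{corollary}\label{cor:Cantor}
A Kazhdan subgroup of $\Mod(\R^2,C)$ which preserves a probability
measure of full support on $C$ acts on $C$ through a finite abelian
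group.
\end{corollary}
\begin{proof}
Identify the plane with the interior of $\Pi$. Then $\Mod(\Pi,C)$ is a
central extension of $\Mod(\R^2,C)$ by the cyclic group generated by the
boundary twist. By lemma~\ref{lemma:central} and theorem~\ref{thm:main},
the commutator subgroup of our group fixes $C$ pointwise.
\end{proof}
\begin{example}
A finite index subgroup of $\SL(3,\Z)$ acts faithfully on the Cantor set
$\Z_2^3$ of triples of $2$-adic integers, preserving Haar measure.
However we embed this Cantor set in the plane, the action does not extend
to an action on the plane, even up to isotopy.
\end{example}

\section{The sphere}\label{sec:sphere}
\begin{remark}
Our proof increases the total flux $t$ continuously, and the boundary of
the square absorbs its fractional part. On the sphere there is no
boundary, so the character $\chi$ exists only for integer $t$, and
proposition~\ref{prop:persist} gives no way to get from one integer to
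the next. For this reason we have not decided whether
theorem~\ref{thm:surfaces} holds on the sphere or the projective plane.
\end{remark}
\begin{remark}
For a general Kazhdan group we have not removed the hypothesis on isotopy
classes from theorem~\ref{thm:surfaces}. It holds automatically on any
surface whose mapping class group has no infinite Kazhdan subgroup, for
example the disc, the annulus, the torus and the Klein bottle.
\end{remark}

\end{document}
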